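\documentclass[11pt,fleqn]{article}
\usepackage[paper=a4paper]{geometry}
\usepackage[small]{titlesec}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcounter{para}[section]
\renewcommand\thepara{\thesection.\arabic{para}}
\newcommand\para{\par\medskip\refstepcounter{para}\noindent\textbf{\thepara.}\ }
\swapnumbers
\newtheorem{Theorem}[para]{Theorem}
\newtheorem*{Lemma*}{Lemma}
\newtheorem*{Proposition*}{Proposition}
\theoremstyle{definition}
\newtheorem*{Definition*}{Definition}
\newtheorem*{Example*}{Example}
\newtheorem{Remark}[para]{Remark}

\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\PP{\mathbb P}
\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\C{\mathcal C}
\newcommand\N{\mathcal N}
\newcommand\g{\mathfrak g}
\newcommand\gl{\mathfrak{gl}}
\newcommand\fsp{\mathfrak{sp}}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
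\newcommand\fh{\mathfrak h}
\newcommand\fj{\mathfrak j}
\newcommand\fk{\mathfrak k}
\newcommand\fl{\mathfrak l}
\newcommand\fn{\mathfrak n}
\newcommand\fs{\mathfrak s}
\newcommand\ft{\mathfrak t}
\newcommand\ot{\otimes}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\adj{adj}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\pr{pr}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\st{\mathsf{st}}

\title{Gelfand-Tsetlin modules over $\fsp(2n)$\\
and Ovsienko's theorem in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Restriction from $\fsp(2n)$ to $\fsp(2n-2)$ has multiplicities, which
obstructs the usual definition of Gelfand-Tsetlin modules in type $C$. We
develop such a theory using the subalgebra $\Gamma$ of $U=U(\fsp(2n,\CC))$
generated by the centers along a chain that includes the odd symplectic Lie
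algebras. We prove that $\Gamma$ is a maximal commutative Harish-Chandra
subalgebra, that $U$ is free over it, and that each of its characters occurs in
a nonzero finite number of simple Gelfand-Tsetlin modules. These are quotients
of a single module of finite length. We compute its support for all characters,
and its multiplicities for all nondegenerate characters, however singular. We
also prove freeness and finiteness for every semisimple Lie algebra, with
$\Gamma$ replaced by a limit of shift of argument subalgebras attached to a
chain of Levi subalgebras.
\end{abstract}
\noindent\textbf{MSC 2020 Classification:} 17B10, 17B35.\\
\noindent\textbf{Keywords:} Gelfand-Tsetlin modules, symplectic Lie algebras,
Harish-Chandra subalgebras, shift of argument.

\section{Introduction}
Gelfand-Tsetlin modules, GT modules for short, descend from the bases that
Gelfand and Tsetlin found in \cite{GT} for the finite dimensional
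representations of $\gl(n,\CC)$. These bases diagonalize the commutative algebra
generated by the centers of $U(\gl(1)),\ldots,U(\gl(n))$, whose characters are
recorded by triangular tableaux. Drozd, Futorny and Ovsienko \cite{DFO} began
the study of all modules on which this algebra acts locally finitely. Their
starting point was that it is a \emph{Harish-Chandra subalgebra}. For a
commutative subalgebra $\Gamma$ of an algebra $U$, this means that
$\Gamma u\Gamma$ is finitely generated as a left and as a right $\Gamma$-module
for each $u\in U$.

The theory rests on two results of Ovsienko \cite{Ovs1,Ovs2}: the algebra
$U(\gl(n))$ is free over its GT subalgebra, and every character lifts to a
nonzero finite number of simple GT modules. Ram\'irez and Zadunaisky \cite{RZ}
attached a tableaux module to an arbitrary character and computed its support
and multiplicities, see also \cite{EMV}. The simple modules were later
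classified by means of Coulomb branches and diagram algebras
\cite{KTWWY,Web,SW}.

The chain of orthogonal Lie algebras is also multiplicity free, and parts of the
theory have been carried over to it, see for instance \cite{CE,Dis}. The chain
of symplectic Lie algebras is not. Its centers generate a subalgebra that is too
small, even after adding the Cartan subalgebra, and Molev's bases \cite{Mol} of
the finite dimensional representations are built from twisted Yangians instead.
As far as we know, there has been no analogue of the results above for
$\fsp(2n)$ beyond the ranks in which it is of type $A$ or $B$.

The purpose of this article is to supply one. Between $\fsp(2k-2)$ and
$\fsp(2k)$ lies the stabilizer $\fj_k$ of a vector, known as the odd symplectic
or Jacobi Lie algebra \cite{Sht,Pro}. Let $\Gamma\subset U=U(\fsp(2n))$ be
generated by the centers of the enveloping algebras of
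\begin{align*}
\fj_1\subset\fsp(2)\subset\fj_2\subset\fsp(4)\subset\cdots\subset\fj_n
\subset\fsp(2n).
\end{align*}
We prove that $\Gamma$ is a maximal commutative polynomial subalgebra over which
$U$ is free (Theorem \ref{T:free}). It is a Harish-Chandra subalgebra, and for
every character $\chi$ the module $V(\chi)=U/U\ker\chi$ is a nonzero GT module
of finite length, with all simple GT modules containing $\chi$ among its
quotients (Theorem \ref{T:finite}). The support of $V(\chi)$ consists of all
integral shifts of a tableau of $\chi$. If $\chi$ is nonzero on the centers of
the Lie algebras $\fj_k$, a condition we call nondegeneracy, the multiplicities
obey the formula of \cite{RZ} with signed permutations in place of permutations
(Theorem \ref{T:main}). The resulting category contains the finite dimensional
modules, category $\mathcal O$, and families of modules of Whittaker type.

The argument runs as follows. Since $\Gamma$ contains root vectors, $U$ is not a
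Galois order over it, and the methods of type $A$ do not apply directly. We
first show that the zero set of the symbols of the generators of $\Gamma$ is
isotropic. This comes down to the finiteness of a set of orbits on pairs of
flags, and it gives both freeness and finite length. Next we invert the root
vectors in $\Gamma$. The chain then behaves like a chain of reductive algebras,
and we can describe the generic modules. Finally, freeness carries this
description to all characters, including those on which the inverted elements
vanish.

The first step has a version for any semisimple Lie algebra $\g$. The GT
subalgebra of type $A$ is a limit of shift of argument subalgebras, and each
chain of Levi subalgebras of $\g$ gives such limits \cite{Shu,Ryb,HKRW}. Theorem
\ref{T:all-types} shows that both of Ovsienko's results hold for all of them, if
lifting a character is understood as having an eigenvector. Freeness was known
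for the GT limit in type $A$, and for the shift of argument subalgebras of
regular elements themselves, by work of Moreau \cite{Mor}.

The algebra $\Gamma$ is not new. It appears, as a nilpotent limit of shift of
argument subalgebras, in the work of Molev and Yakimova \cite{MY}, and the
symmetric invariants of $\fj_k$ are known from \cite{PPY}. Our proofs of isotropy
are modeled on Ginzburg's treatment of the global nilpotent cone \cite{Gin}. The
use of freeness to compute singular multiplicities follows Futorny and Ovsienko
\cite{FO1,FO2}, see also \cite{Web}.

\bigskip

Section \ref{PRELIM} contains a general criterion for freeness and finiteness.
Section \ref{GT} introduces $\Gamma$, its modules and its tableaux, and section
\ref{VARIETY} studies the geometry of its symbols. The modules $V(\chi)$ are
analyzed in section \ref{SINGULAR}. Section \ref{OTHER} deals with arbitrary
semisimple Lie algebras.

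\section{Preliminaries}
\label{PRELIM}

\para
We work over $\CC$ and write $Z(\fa)$ for the center of $U(\fa)$. A reductive
Lie algebra $\g$ is identified with its dual through an invariant form
$\langle\,,\rangle$, so the symbol of an element of $U(\g)$ is a homogeneous
polynomial function on $\g$. If $\B$ is the flag variety of $\g$, then $T^*\B$
is the set of pairs $(\fb,X)$ with $\fb$ a Borel subalgebra and
$X\in[\fb,\fb]$. It maps onto the nilpotent cone. Bimodules over a commutative
algebra $\A$ are viewed as modules over $\A\ot\A$.

\para\label{isotropic}
\textbf{Isotropic subsets.}
We begin with a well-known remark.
\begin{Lemma*}
Let an algebraic group act on a smooth variety $M$, and let $M_0\subset M$ be a
finite union of orbits. Let $Y\to T^*M$ be a morphism from a smooth irreducible
variety, whose image lies over $M_0$ and in the zero fiber of the moment map.
Then the symplectic form pulls back to zero on $Y$.
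\end{Lemma*}
\begin{proof}
A dense open subset of $Y$ maps to the conormal bundle of a single orbit, where
the Liouville form vanishes.
\end{proof}

By a \emph{cover} of an irreducible variety $Y$ we mean a dominant morphism to
$Y$ from a smooth irreducible variety. The vanishing of a differential form can
be tested on a cover, and any two covers have a common cover. A morphism
$X\colon Y\to\g$ with nilpotent values lifts to $T^*\B$ on some cover. Two lifts
give the same pullback of the symplectic form, by the lemma applied to the
covector $(X,-X)$ on $\B\times\B$.
\begin{Definition*}
The morphism $X$ is \emph{isotropic} if this pullback is zero. A closed subset
$\N$ of the nilpotent cone is \emph{isotropic} if every morphism from an
irreducible variety to $\N$ is isotropic.
\end{Definition*}
In this case the preimage of $\N$ in $T^*\B$ is isotropic in the usual sense.
Hence both $\N$ and its preimage have dimension at most $\dim\B$.

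\para\label{criterion}
\textbf{Lifting characters.}
The next result will be applied twice. Its first item is the argument of
\cite{FO1}.
\begin{Proposition*}
Let $\g$ be semisimple, and let $\A\subset U(\g)$ be a subalgebra that contains
$Z(\g)$ and is generated by $\dim\B+\rk\g$ commuting elements. Assume that the
common zeros of their symbols form an isotropic subset $\N$ of the nilpotent
cone. For a character $\chi$ of $\A$ set $V(\chi)=U(\g)/U(\g)\ker\chi$.
\begin{enumerate}
\item The algebra $\A$ is a polynomial algebra in the given elements. The
algebra $U(\g)$ is free as a left and as a right $\A$-module, and $S(\g)$ is
free over $\gr\A$, with bases that contain $1$.
\item The module $V(\chi)$ is nonzero, and its length is bounded by a constant
that does not depend on $\chi$.
\item The simple modules that have an eigenvector of eigenvalue $\chi$ are the
simple quotients of $V(\chi)$, so their number is finite and nonzero. Every
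eigenspace of $\A$ in a module of finite length is finite dimensional.
\end{enumerate}
\end{Proposition*}
\begin{proof}
We have $\dim\g=2\dim\B+\rk\g$ and $\dim\N\le\dim\B$, so the symbols form a
homogeneous regular sequence. Thus they are algebraically independent, and
$S(\g)$ has a homogeneous basis containing $1$ over the algebra they generate.
Any lift of this basis is a basis of $U(\g)$ over $\A$ on either side. This
proves the first item, and shows that $V(\chi)\ne0$.

By \cite{BB} there is a sheaf $\mathcal D$ of twisted differential operators on
$\B$, corresponding to the central character of $V(\chi)$, for which the global
sections functor is exact. This functor sends simple modules to simple modules
or zero, and it sends $\mathcal D\ot_{U(\g)}V(\chi)$ to $V(\chi)$. The associated
graded sheaf of this cyclic $\mathcal D$-module is a quotient of the structure
sheaf of the subscheme of $T^*\B$ cut out by the symbols. That subscheme has
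dimension at most $\dim\B$ and is independent of $\chi$. So the
$\mathcal D$-module is holonomic, and its length is at most the sum of the
multiplicities of the components of the subscheme.

Finally, the $\chi$-eigenspace of a module $M$ is
$\operatorname{Hom}(V(\chi),M)$. This space is finite dimensional if $M$ has
finite length, because simple $U(\g)$-modules have only scalar endomorphisms.
\end{proof}

\para\label{standard}
We record three standard facts for later reference.
\begin{enumerate}
\item[(a)] If $D$ and $s$ are operators on a vector space $M$, with $D$ locally
nilpotent and $[D,s]=1$, then $M=\CC[s]\ot\ker D$. The same holds for several
mutually commuting pairs. If an algebra contains a Weyl algebra whose generators
are locally $\ad$-nilpotent, then it is the tensor product of this Weyl algebra
and its centralizer.
\item[(b)] Let $\fa$ be semisimple, let $R$ be an algebra containing $U(\fa)$,
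and let $E\subset R$ be a finite dimensional $\ad\fa$-submodule. Through the
Harish-Chandra isomorphism, elements of $Z(\fa)\ot Z(\fa)$ are functions of two
weights. Any element that vanishes at $(\lambda+\nu,\lambda)$, for all $\lambda$
and all weights $\nu$ of $E$, annihilates $E$ \cite[Theorem 2.5]{BG}.
\item[(c)] If $\fa$ is semisimple over a field of characteristic zero, every
nonzero two-sided ideal of $U(\fa)$ contains a nonzero central element
\cite[4.2.2]{Dix}.
\end{enumerate}

\section{Gelfand-Tsetlin modules}
\label{GT}
From here until the end of section \ref{SINGULAR} we fix $n\ge1$ and put
$U=U(\fsp(2n,\CC))$.

\para\label{chain}
Let $E_k$ be the symplectic space with basis $e_1,f_1,\ldots,e_k,f_k$, where
$\omega(e_i,f_i)=1$ and different pairs are orthogonal. We realize
$\g_k=\fsp(2k)$ as $S^2E_k$, letting $ab$ act by
$u\mapsto\omega(a,u)b+\omega(b,u)a$. The stabilizer of $e_k$ in $\g_k$ is
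\begin{align*}
\fj_k=\g_{k-1}\ltimes\fh_k,\qquad \fh_k=e_kE_{k-1}\oplus\CC z_k,\qquad
z_k=e_k^2 .
\end{align*}
Here $\fh_k$ is a Heisenberg algebra, and $z_k$ is central in $\fj_k$. Let $h_k$
be the multiple of $e_kf_k$ with $[h_k,z_k]=2z_k$. These elements span a Cartan
subalgebra $\ft$ of $\g_n$, and we write $T$ for the corresponding torus.

For $F=ab\in\g_{k-1}$ put
\begin{align*}
F'=F-\tfrac12\big((e_ka)(e_kb)+(e_kb)(e_ka)\big)z_k^{-1}\in U(\fj_k)[z_k^{-1}].
\end{align*}
The elements $F'$ commute with $\fh_k$ and span a copy $\g'_{k-1}$ of
$\g_{k-1}$, and
\begin{align*}
U(\fj_k)[z_k^{-1}]=U(\g'_{k-1})\ot U(\fh_k)[z_k^{-1}].
\end{align*}
The center of this algebra is $Z(\g'_{k-1})[z_k^{\pm1}]$. The Harish-Chandra
isomorphism identifies $Z(\g_k)$ with the symmetric polynomials in
$x_{k,1}^2,\ldots,x_{k,k}^2$, and $Z(\g'_{k-1})$ with the symmetric polynomials
in $y_{k,1}^2,\ldots,y_{k,k-1}^2$. We use the standard coordinates, in which the
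weight lattices are $\ZZ^k$ and $\ZZ^{k-1}$. Set
\begin{align*}
P_k(t)=\prod_{i=1}^k(t^2-x_{k,i}^2),\qquad
Q_k(t)=z_k\prod_{j=1}^{k-1}(t^2-y_{k,j}^2).
\end{align*}

\para\label{normal-form}
\textbf{A normal form.}
Fix $k$ and write $e=e_k$, $f=f_k$. Every $X\in\g_k$ has a unique expression
\begin{align*}
X=X'+af^2+2fu+ew,\qquad X'\in\g_{k-1},\ a\in\CC,\ u\in E_{k-1},\ w\in E_k .
\end{align*}
The orthogonal of $\fj_k$ is $eE_k$, so $S(\fj_k)$ consists of the polynomials
in $X'$, $a$ and $u$. The function $z_k$ is a nonzero multiple of $a$.

Suppose $a\neq0$ and put $X''=X'-u^2/a$. Completing the square, we find an
element of $\exp\fh_k$ that conjugates $X$ to
\begin{align*}
X''+af^2+ew''+ce^2,\qquad w''\in E_{k-1},\ c\in\CC .
\end{align*}
For fixed $X'$, $a$ and $u$, a polynomial change of coordinates replaces $w$ by
$w''$, $c$ and one further parameter, namely the coefficient of $ef$ that is
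removed in the last step. Taking Schur complements we obtain
\begin{align}
\det(t-X'')&=\det(t-X')\big(1+2a^{-1}\omega(u,(t-X')^{-1}u)\big),
\label{E:first}\\
\det(t-X)&=\det(t-X'')\big(t^2+4ac+2a\,\omega(w'',(t-X'')^{-1}w'')\big),
\label{E:second}\\
\omega(e,\adj(t-X)e)&=-2a\det(t-X''),\label{E:third}
\end{align}
where $\adj$ denotes the adjugate matrix. The left side of \eqref{E:third} is
polynomial in $X$ and invariant under the stabilizer of $e$. By the right side
it is even in $t$ and does not depend on $w$. Hence its coefficient $\beta_m$ at
$t^{2(k-1-m)}$, for $0\le m\le k-1$, is an element of $S(\fj_k)^{\fj_k}$ of
degree $2m+1$. It has the same $T$-weight as $z_k$.

\para\label{center}
In principle the coefficients of $Q_k$ could have poles along $z_k=0$. They do
not.
\begin{Lemma*}
The coefficients of $Q_k(t)$ lie in $Z(\fj_k)$, and their symbols are nonzero
multiples of $\beta_0,\ldots,\beta_{k-1}$.
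\end{Lemma*}
\begin{proof}
Write $z=z_k$. The symmetrization of $\beta_m$ lies in $Z(\fj_k)$ and has the
weight of $z$, so it equals $zc_m$ with $c_m\in Z(\g'_{k-1})$. Setting $u=0$ in
\eqref{E:third}, we see that the leading term of $c_m$ is a nonzero multiple of
the $m$-th elementary symmetric polynomial in the $y_{k,j}^2$. It is enough to
show that $c_m$ has degree at most one in each $y_{k,j}^2$, for then $c_m$ is a
linear combination of the elementary symmetric polynomials of degree at most
$m$. This is clear if $k\le2$.

Let $k\geq3$ and let $\fs$ be the span of $h_1,\ldots,h_{k-2}$. A generic
integral element of $\fs$ splits $\fj_k$ as $\fj_-\oplus\fj_0\oplus\fj_+$,
according to the sign of its eigenvalues. Here $\fj_0=\fs\oplus\fk$ with
$\fk\cong\fj_2$. On elements of $\fs$-weight zero, reduction modulo the left
ideal generated by $\fj_+$ is a homomorphism $\pr$ with values in
$U(\fj_0)[z^{-1}]$. It sends elements of $U(\fj_k)$ to $U(\fj_0)$.

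By the formula for $F'$, this left ideal contains $F'$ whenever
$F\in\g_{k-1}\cap\fj_+$. Moreover $\pr(h_i')-h_i$ is a constant for $i\le k-2$,
and $\pr(F')=F'$ for $F\in\g_{k-1}\cap\fk$. So on $Z(\g'_{k-1})$ the map $\pr$
is a parabolic Harish-Chandra homomorphism. It replaces $k-2$ of the variables
by the $h_i$, shifted by constants, and it replaces the last one by the variable
$y$ attached to $\fk$.

By the case $k=2$, the element $\Delta=zy^2$ lies in $U(\fk)$. It is not
divisible by $z$, since its symbol is not, by \eqref{E:first} and
\eqref{E:third}. Let $p$ be the degree of $c_m$ in $y^2$. Then $z^p\pr(c_m)$ is
congruent modulo $z$ to $\Delta^p$ times a nonzero element of $U(\fs)$. This is
nonzero in the domain $U(\fj_0)/(z)$. As $z\pr(c_m)\in U(\fj_0)$, we must have
$p\le1$.
\end{proof}

\para\label{definition}
Let $\Gamma\subset U$ be the algebra generated by the coefficients of all the
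$P_k$ and $Q_k$. Leaving out the leading coefficients of the $P_k$, there are
$n(n+1)$ generators. They commute, since each one is central in the enveloping
algebra of a member of the chain. We will see in Theorem \ref{T:free} that they
are algebraically independent, and that $\Gamma$ contains all the centers along
the chain.
\begin{Definition*}
A \emph{Gelfand-Tsetlin module} is a finitely generated $U$-module $M$ on which
$\Gamma$ acts locally finitely. We denote by $M[\chi]$ the generalized
eigenspace of a character $\chi$. The \emph{support} of $M$ is the set of all
$\chi$ with $M[\chi]\ne0$.
\end{Definition*}
Every module in category $\mathcal O$, for a Borel subalgebra containing $\ft$
and the $z_k$, is a GT module. Indeed, the coefficients of $P_k$ preserve its
weight spaces, and those of $Q_k$ act locally nilpotently because they raise
weights.

\para\label{tableaux}
\textbf{Gelfand-Tsetlin tableaux.}
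A character $\chi$ of $\Gamma$ amounts to a list of polynomials
\begin{align*}
\chi(P_k)=\prod_{i=1}^k(t^2-x_{k,i}^2),\qquad
\chi(Q_k)=\zeta_k\prod_{j=1}^{m_k}(t^2-y_{k,j}^2),\qquad 0\le m_k\le k-1,
\end{align*}
where the entries are now complex numbers, and $m_k=0$ if $\zeta_k=0$. We call
$v=(\zeta,x,y)$ a \emph{tableau} and write $\chi=\chi_v$. We say that $v$ and
$\chi_v$ are \emph{nondegenerate} if $\chi_v(z_k)\neq0$ for all $k$. This means
that $\zeta_k\ne0$ and $m_k=k-1$. For $n=3$ a nondegenerate tableau consists of
three nonzero scalars and the array
\begin{align*}
\begin{array}{ccccc}
x_{3,1}&&x_{3,2}&&x_{3,3}\\
&y_{3,1}&&y_{3,2}\\
&x_{2,1}&&x_{2,2}\\
&&y_{2,1}\\
&&x_{1,1}
\end{array}
\end{align*}
In a degenerate tableau some $y$-entries are missing, or some $\zeta_k$ is zero.

Let $\Lambda\cong\ZZ^{n(n-1)}$ be the group of integral arrays of this shape
with top row zero. For $\delta\in\Lambda$ we obtain $v+\delta$ by adding
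$\delta$ to the entries that are present in $v$, keeping the $\zeta_k$ fixed.
Let $W$ be the product of the groups of signed permutations of all rows except
the top one. For nondegenerate $v$ we denote by $\st(v)$ its stabilizer in $W$,
and put
\begin{align*}
W(v)=\{w\in W\mid wv-v\in\Lambda\}.
\end{align*}
This group measures how singular $v$ is. It is trivial exactly when, below the
top row, no entry lies in $\frac12\ZZ$ and no two entries of a row have integral
sum or difference.

\section{The Gelfand-Tsetlin variety}
\label{VARIETY}
We now study the map $\g_n\to\CC^{n(n+1)}$ given by the symbols of the
generators of $\Gamma$.

\para\label{nilfiber}
Let $\N_k\subset\g_k$ be the zero set of the symbols of the generators coming
from $P_l$ and $Q_l$ with $l\le k$. If $X$ is nilpotent then
$\adj(t-X)=\sum_mt^{2k-1-m}X^m$. So by Lemma \ref{center}, $X\in\N_k$ if and
only if
\begin{align*}
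X\text{ is nilpotent},\qquad \omega(e_k,X^me_k)=0\text{ for all }m,\qquad
X'\in\N_{k-1}.
\end{align*}
Identify the flag variety $\B_k$ of $\g_k$ with the set of complete isotropic
flags $F_1\subset\cdots\subset F_k$ in $E_k$. Let $\B_k^e$ be the subset where
$e_k\in F_k$.
\begin{Lemma*}
The group $Sp(E_{k-1})$ has finitely many orbits on $\B_k^e\times\B_{k-1}$.
\end{Lemma*}
\begin{proof}
A Lagrangian subspace containing $e_k$ lies in $\CC e_k\oplus E_{k-1}$, so it
equals $\CC e_k\oplus L$ with $L\subset E_{k-1}$ Lagrangian. Hence a point of
$\B_k^e\times\B_{k-1}$ consists of $L$, a flag $F'\in\B_{k-1}$, and a complete
flag in $\CC e_k\oplus L$. By the Bruhat decomposition the pairs $(L,F')$ form
finitely many orbits. The stabilizer of such a pair is the intersection of a
parabolic and a Borel subgroup. Its image in the Levi quotient $GL(L)$ is
therefore a Borel subgroup, and it fixes $e_k$. We conclude because a Borel
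subgroup of $GL(k-1)$ has finitely many orbits on the flag variety of $GL(k)$
\cite{Has}.
\end{proof}

\begin{Proposition*}
The set $\N_k$ is isotropic.
\end{Proposition*}
\begin{proof}
We use induction on $k$, starting from $\g_0=0$. If $X\in\N_k$, the vectors
$X^me_k$ span an $X$-stable isotropic subspace. Since $X$ is nilpotent, this
subspace is a member of an $X$-stable complete isotropic flag $F$, and
$F\in\B_k^e$. Also $X'$ is nilpotent, so it stabilizes some $F'\in\B_{k-1}$.

Given a morphism $X\colon Y\to\N_k$, we can choose $F$ and $F'$ algebraically on
a cover of $Y$. Then $((F,X),(F',-X'))$ is a morphism to
$T^*(\B_k\times\B_{k-1})$ that lies over $\B_k^e\times\B_{k-1}$. The moment map
of $Sp(E_{k-1})$ vanishes on it, because $X'$ is the projection of $X$ to
$\g_{k-1}$. By the lemma above and Lemma \ref{isotropic}, the lifts $(F,X)$ and
$(F',X')$ give the same $2$-form on the cover. The second one gives zero by
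induction.
\end{proof}

\para\label{general-fiber}
The general fibers are simpler.
\begin{Lemma*}
A general fiber of the map $\g_n\to\CC^{n(n+1)}$ is irreducible.
\end{Lemma*}
\begin{proof}
In the notation of \ref{normal-form}, a fiber prescribes $a$, $\det(t-X'')$ and
$\det(t-X)$ at each level $k$. We may assume that $a\neq0$, and that these
polynomials have simple roots and are pairwise coprime. If $A\in\g_{k-1}$ has
distinct eigenvalues $\pm\lambda_i$, and $u$ has coordinates $u_{\pm i}$ in a
symplectic eigenbasis, then
\begin{align*}
\omega(u,(t-A)^{-1}u)=\pm\sum_{i=1}^{k-1}
\frac{2\lambda_iu_iu_{-i}}{t^2-\lambda_i^2}.
\end{align*}
Once $X'$ is chosen, equation \eqref{E:first} therefore says exactly that the
products $u_iu_{-i}$ take certain nonzero values. So $u$ ranges over a torus of
dimension $k-1$. Once $u$ is chosen, equation \eqref{E:second} determines $c$ and
confines $w''$ in the same way to a torus of dimension $k-1$, while the last
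parameter is free.

Thus the fiber is built by a tower of surjective morphisms whose fibers are
irreducible of constant dimension. Its dimension is $\sum_k(2k-1)=n^2$, and only
one component has that dimension. There are no others, since the fiber is
defined by $n(n+1)$ equations in a space of dimension $2n^2+n$.
\end{proof}

\begin{Theorem}\label{T:free}
The algebra $\Gamma$ is a polynomial algebra in $n(n+1)$ variables, and $U$ is
free as a left and as a right $\Gamma$-module. Moreover $\Gamma$ is a maximal
commutative subalgebra of $U$, and it is generated by the centers $Z(\g_k)$ and
$Z(\fj_k)$.
\end{Theorem}
\begin{proof}
Since $\dim\B_n+\rk\g_n=n(n+1)$, Proposition \ref{nilfiber} shows that
Proposition \ref{criterion} applies to $\Gamma$. This gives the first sentence.

Let $u\in U$ commute with $\Gamma$. Its symbol Poisson commutes with $\gr\Gamma$.
A Poisson commutative subalgebra of $S(\g_n)$ has transcendence degree at most
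$\frac12(\dim\g_n+n)=n(n+1)$, so the symbol is algebraic over $\gr\Gamma$. By
Lemma \ref{general-fiber} it lies in the fraction field of $\gr\Gamma$, and by
freeness it lies in $\gr\Gamma$. Subtracting an element of $\Gamma$ and using
induction on the degree, we get $u\in\Gamma$. This applies in particular to the
elements of $Z(\fj_k)$.
\end{proof}

\section{Singular GT modules}
\label{SINGULAR}
For each character $\chi$ of $\Gamma$ we keep the notation
$V(\chi)=U/U\ker\chi$, and we denote the class of $1$ by $1_\chi$. We study these
modules through the structure of $U$ as a $\Gamma$-bimodule.

\para\label{reduction}
The $z_k$ commute and are locally $\ad$-nilpotent, so we can invert them and form
algebras $\Gamma_z\subset U_z$. The first is the coordinate ring of the set of
nondegenerate characters. It is generated by the $z_k^{\pm1}$, the $Z(\g_k)$ and
the $Z(\g'_{k-1})$. The last two kinds of generators commute with $\ft$.

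Let $\C$ be the centralizer of $z_1,\ldots,z_n$ in $U_z$. The elements
$s_k=-\frac12h_kz_k^{-1}$ commute with each other, and $[z_k,s_l]$ is $1$ for
$k=l$ and $0$ otherwise. By \ref{standard}(a), multiplication gives
\begin{align}\label{E:splitting}
U_z=U(\ft)\ot\C .
\end{align}
In particular $\C$ is a direct summand of $U_z$ as a right $\Gamma_z$-module,
and so it is projective.

Fix nonzero scalars $\zeta_k$, and consider $U$-modules $M$ on which each
$z_k-\zeta_k$ is locally nilpotent. Let $M^\circ$ be the joint kernel of these
operators. Again by \ref{standard}(a) we have $M=U(\ft)\ot M^\circ$. Hence
$M^\circ\cong M/\ft M$, the functor $M\mapsto M^\circ$ is exact, and
\begin{align*}
M[\chi]=U(\ft)\ot M^\circ[\chi].
\end{align*}
The factor $U(\ft)$ is always present, so the meaningful \emph{multiplicity} of
a nondegenerate character $\chi$ in $M$ is $\dim M^\circ[\chi]$. All of this
applies to $V(\chi)$ when $\chi$ is nondegenerate, and \eqref{E:splitting} gives
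$V(\chi)^\circ=\C/\C\ker\chi$.

\para\label{shifts}
\textbf{Shifts.}
For $\delta\in\Lambda$ let $D_\delta$ be the closure in
$\operatorname{Specm}(\Gamma\ot\Gamma)$ of the set of pairs
$(\chi_{v+\delta},\chi_v)$ with $v$ nondegenerate. It is irreducible of
dimension $n(n+1)$, it depends only on the $W$-orbit of $\delta$, and its
nondegenerate part is finite over each factor.
\begin{Lemma*}
\begin{enumerate}
\item For any tableau $v$, a pair $(\chi',\chi_v)$ lies in some $D_\delta$ if
and only if $\chi'\in\{\chi_{v+\delta}\mid\delta\in\Lambda\}$.
\item For each $u\in U_z$, the bimodule $\Gamma_zu\Gamma_z$ is supported on a
finite union of sets $D_\delta$. If $u\in\C$, the union can be chosen so that its
radical ideal annihilates $u$.
\end{enumerate}
\end{Lemma*}
\begin{proof}
The set $D_\delta$ is a product of one factor for each $P_k$ and each $Q_k$. For
$P_k$ no new points appear in the closure, since a finite map has closed image.
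For $Q_k$, consider the pairs
\begin{align*}
\Big(\zeta\prod_j\big(a_j^2t^2-(c_j+\delta_ja_j)^2\big),\
\zeta\prod_j\big(a_j^2t^2-c_j^2\big)\Big),\qquad
\zeta\in\CC,\quad (a_j,c_j)\ne(0,0),
\end{align*}
where the $\delta_j$ are the entries of $\delta$ in that row. They form the cone
over an image of $(\PP^1)^{k-1}$. This cone is closed and irreducible, so it is
the factor in question. A factor of the product with $a_j=0$ is the same constant
in both polynomials, and the others have their roots shifted by $\delta_j$. This
proves the first item.

For the second, let first $u\in\C$. Multiplying by powers of the $z_k$, we may
assume that $u\in U$. We claim that $u$ lies in a finite dimensional
$\ad$-module for each $\g_k$ and each $\g'_{k-1}$. This is clear for $\g_k$. The
centralizer of $z_k$ in $U[z_k^{-1}]$ contains the Weyl algebra generated by the
$e_ke_i$ and $z_k^{-1}e_kf_i$ with $i<k$. By \ref{standard}(a), $u$ is a sum of
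products $wc$ with $w$ in this Weyl algebra and $c$ commuting with $\fh_k$. For
$F\in\g_{k-1}$ we have $[F',wc]=w[F,c]$. The claim follows, because
$\ad\g_{k-1}$ is locally finite and preserves the centralizer of $\fh_k$.

Now \ref{standard}(b) shows that, for each row, $u$ is annihilated by the radical
ideal of the graphs of finitely many integral shifts of that row. The top row is
central, and $u$ commutes with the $z_k$. A tensor product of reduced
$\CC$-algebras is reduced, so the assertion for $u\in\C$ follows. For general $u$
we use \eqref{E:splitting}. The ideals attached to the rows commute with $\ft$,
and $u$ is annihilated by a power of each $z_k\ot1-1\ot z_k$.
\end{proof}

\begin{Theorem}\label{T:finite}
The algebra $\Gamma$ is a Harish-Chandra subalgebra of $U$. For every character
$\chi$, the module $V(\chi)$ is a nonzero GT module whose length is bounded in
terms of $n$ alone. The simple GT modules with $\chi$ in their support are the
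simple quotients of $V(\chi)$, so their number is finite and nonzero. Every GT
module has finite length and finite dimensional $\Gamma$-eigenspaces.
\end{Theorem}
\begin{proof}
Let $u\in U$. By Lemma \ref{shifts}, $\Gamma u\Gamma$ has finite rank over
$\Gamma$ on either side. A submodule of finite rank of a free $\Gamma$-module is
contained in a free summand of finite rank, and so it is finitely generated. By
Theorem \ref{T:free}, this proves that $\Gamma$ is a Harish-Chandra subalgebra.

It follows that $\Gamma u1_\chi$ is finite dimensional, so $V(\chi)$ and its
quotients are GT modules. A module with $M[\chi]\ne0$ has an eigenvector of
eigenvalue $\chi$. Any GT module is generated by a finite dimensional
$\Gamma$-submodule, so it has a finite filtration by quotients of modules
$V(\chi)$. The remaining statements now follow from Proposition \ref{criterion}.
\end{proof}

\para\label{support}
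Let $u\in U$ be nonzero. The bimodule $\Gamma u\Gamma$ is finitely generated and
torsion free on each side. Hence each component of its support has dimension
$n(n+1)$ and dominates both factors. By Lemma \ref{shifts}, it is one of the
$D_\delta$. Let $S\subset\Lambda$ be the set of all $\delta$ that arise in this
way as $u$ varies. It is stable under $W$ and contains $0$.
\begin{Lemma*}
A character $\chi'$ lies in the support of $V(\chi)$ if and only if
$(\chi',\chi)\in D_\delta$ for some $\delta\in S$.
\end{Lemma*}
\begin{proof}
Let $O$ be the completion of $\Gamma$ at $\chi$. The module $U\ot_\Gamma O$ is
the union of the submodules $M\ot_\Gamma O$, where $M$ runs over the finitely
generated sub-bimodules of $U$. Each of these is finite over $O$. It is therefore
the direct sum, over all $\chi'$, of the completions of $M$ at the points
$(\chi',\chi)$. Passing to the union, we get a decomposition
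\begin{align*}
U\ot_\Gamma O=\bigoplus_{\chi'}U_{\chi'},
\end{align*}
in which $U_{\chi'}\ne0$ exactly when $(\chi',\chi)$ lies in the support of some
$M$. By Theorem \ref{T:free} each $U_{\chi'}$ is projective over the local ring
$O$, and hence free by Kaplansky's theorem. So it is nonzero if and only if its
reduction modulo the maximal ideal is nonzero. This reduction is
$V(\chi)[\chi']$.
\end{proof}

\para\label{generic}
\textbf{Generic modules.}
All our algebras are defined over $\QQ$, and we mark their rational forms by a
subscript. We call a nondegenerate tableau \emph{generic} if its entries,
including the $\zeta_k$, are algebraically independent over $\QQ$. A generic
character embeds the fraction field $K$ of $\Gamma_\QQ$ in $\CC$. Any two generic
characters differ by an automorphism of $\CC$.
\begin{Proposition*}
We have $S=\Lambda$. If $v$ is generic then $V(\chi_v)$ is simple, and
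$V(\chi_v)^\circ$ is a direct sum of lines indexed by $\delta\in\Lambda$, on
which $\Gamma$ acts by the characters $\chi_{v+\delta}$.
\end{Proposition*}
\begin{proof}
Put $\chi=\chi_v$, so that
$V(\chi)^\circ=(\C_\QQ\ot_{\Gamma_\QQ}K)\ot_K\CC$. A finite reduced $K$-algebra
remains reduced after extending scalars to $\CC$. So the second item of Lemma
\ref{shifts} shows that $V(\chi)^\circ$ is a direct sum of eigenspaces of
$\Gamma$. By Lemma \ref{support}, the eigenvalues are the characters
$\chi_{v+\delta}$ with $\delta\in S$, which are generic and distinct. The
$\chi$-eigenspace is spanned by elements of $\C_\QQ\ot_{\Gamma_\QQ}K$ that
commute with $\Gamma_\QQ$. Clearing denominators and using Theorem \ref{T:free},
we see that it is the line through $1_\chi$.

A proper submodule $M$ of $V(\chi)$ thus has $M^\circ[\chi]=0$. It follows that
$V(\chi)$ has a unique maximal submodule $N$. Put $L=V(\chi)/N$, and consider the
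left ideal
\begin{align*}
I=\{u\in U_\QQ\mid u1_\chi\in N\}.
\end{align*}
Being unique, $N$ is stable under the action of $\Aut(\CC/K)$ on
$V(\chi)=U_\QQ\ot_{\Gamma_\QQ}\CC$, so it is defined over $K$. Hence $N=0$ if
$I=0$.

Since generic characters are conjugate under $\Aut(\CC)$, the ideal $I$ is the
same for all of them. The group $T(\QQ)$ preserves $\Gamma_\QQ$ and permutes the
generic characters, by scaling the $\zeta_k$. So it preserves $I$. Thus $I$ is
stable under each $\ad h_k$, and $Ih_k\subset I$.

The space $L^\circ$ is spanned by eigenvectors with generic eigenvalues $\chi'$.
Each of them is the image of $1_{\chi'}$ under a map from $V(\chi')$ onto the
simple module $L$, so it is killed by $I$. Therefore $I$ annihilates
$U(\ft)L^\circ=L$. But the annihilator of $L$ in $U_\QQ$ is a two-sided ideal
with no nonzero central element, because $\chi$ is generic. By
\ref{standard}(c) it is zero. We conclude that $V(\chi)$ is simple.

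For $\delta\in S$ there is a nonzero map $V(\chi_{v+\delta})\to V(\chi)$, which
must be an isomorphism. This shows that the $\chi_{v+\delta}$-eigenspace of
$V(\chi)^\circ$ is a line. Comparing supports, it also shows that $S+\delta=S$.
So $S$ is a $W$-stable subgroup of $\Lambda$.

To finish, we find for each row below the top an element of $S$ that is zero in
all higher rows and is a signed coordinate vector in the given row. Induction
from the bottom then gives $S=\Lambda$. For the row $x_k$ with $k<n$, take a
nonzero $u\in e_{k+1}E_k\subset\fj_{k+1}$. It commutes with the higher rows, and
it lies in a copy of the vector representation of $\g_k$. By \ref{standard}(b),
any $D_\delta$ in the support of $\Gamma u\Gamma$ gives a suitable $\delta$.

For the row $y_k$ with $k\ge2$, consider the quadratic map
\begin{align*}
\g_k\longrightarrow e_k^\perp/\CC e_k\cong E_{k-1},\qquad X\longmapsto X^2e_k .
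\end{align*}
It is nonzero and $\fj_k$-equivariant, and $\fh_k$ acts trivially on its target.
Symmetrizing its components, we get a copy of the vector representation of
$\g_{k-1}$ in $U(\g_k)$ that commutes with $\fh_k$. On this copy $\ad F'=\ad F$,
so it is also a vector representation of $\g'_{k-1}$. We conclude as before.
\end{proof}

\begin{Theorem}\label{T:main}
Let $v$ be any tableau. The support of $V(\chi_v)$ is
$\{\chi_{v+\delta}\mid\delta\in\Lambda\}$. If $v$ is nondegenerate, the
multiplicity of $\chi_{v+\delta}$ in $V(\chi_v)$ is
\begin{align*}
\dim V(\chi_v)^\circ[\chi_{v+\delta}]=\frac{\#W(v)}{\#\st(v+\delta)} .
\end{align*}
In that case, summing over the simple GT modules $L$ with $\chi_v$ in their
support,
\begin{align*}
1\le\sum_L\dim L^\circ[\chi_v]\le\frac{\#W(v)}{\#\st(v)}
\le\prod_{k=1}^{n-1}(2^kk!)^2 .
\end{align*}
\end{Theorem}
\begin{proof}
The support is given by Lemma \ref{support}, the equality $S=\Lambda$, and the
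first item of Lemma \ref{shifts}.

Let $v$ be nondegenerate. Let $O$ be the ring of formal power series on the space
of nondegenerate tableaux at the point $v$, and let $\tilde v$ be the
tautological tableau with entries in $O$. The character $\chi_{\tilde v}$ makes
$O$ a flat $\Gamma_z$-algebra. By Lemma \ref{shifts}, $\C$ is a union of
bimodules that are finitely generated over $\Gamma_z$ on the right, and by
\ref{reduction} it is projective. As in the proof of Lemma \ref{support},
\begin{align*}
\C\ot_{\Gamma_z}O=\bigoplus_{\chi'}\C_{\chi'},
\end{align*}
where $\C_{\chi'}$ is a free $O$-module whose reduction is
$V(\chi_v)^\circ[\chi']$.

We compute the rank of $\C_{\chi'}$ over the fraction field $\Omega$ of $O$. The
entries of $\tilde v$ are algebraically independent. Proposition \ref{generic}
describes $\C_\QQ\ot_{\Gamma_\QQ}K$ after adjoining such entries, and this
description is unaffected by extending scalars. So $\C\ot_{\Gamma_z}\Omega$ is a
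direct sum of lines indexed by $\delta'\in\Lambda$, on which $\Gamma$ acts by
$\chi_{\tilde v+\delta'}$. This character takes values in $O$ and reduces to
$\chi_{v+\delta'}$. Hence its line belongs to the summand
$\chi'=\chi_{v+\delta'}$, and
\begin{align*}
\dim V(\chi_v)^\circ[\chi_{v+\delta}]
=\#\{\delta'\in\Lambda\mid\chi_{v+\delta'}=\chi_{v+\delta}\}.
\end{align*}
The tableaux $v+\delta'$ counted here form the orbit of $v+\delta$ under $W(v)$,
and $\st(v+\delta)\subset W(v)$. This proves the formula.

Finally, by Theorem \ref{T:finite} there is at least one $L$, and each is a
composition factor of $V(\chi_v)$. The functor $M\mapsto M^\circ[\chi_v]$ is
exact, so the sum is at most the multiplicity of $\chi_v$ in $V(\chi_v)$. The
last bound is the order of $W$.
\end{proof}

In particular, a nondegenerate tableau with $W(v)=\st(v)$ belongs to exactly one
simple GT module, where it has multiplicity one.

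\begin{Example*}
For $n=1$ the nondegenerate modules $V(\chi)$ are the simple Whittaker modules of
$\mathfrak{sl}(2)$. For $n=2$ a nondegenerate tableau has two entries below the
top row, $x_{1,1}$ and $y_{2,1}$. The multiplicity of a character of the support
in $V(\chi)$ is $1$, $2$ or $4$, according to whether none, one or both of these
two entries of its tableau are nonzero elements of $\frac12\ZZ$.
\end{Example*}

\section{Other semisimple Lie algebras}
\label{OTHER}

\para\label{limits}
Let $\g$ be semisimple with Cartan subalgebra $\ft$, and let
$\mu_1,\ldots,\mu_r\in\ft$. Put $\fl_0=\g$, let $\fl_k$ be the centralizer of
$\mu_k$ in $\fl_{k-1}$, and assume that $\fl_r=\ft$. Denote by $X_k$ the
projection of $X\in\g$ to $\fl_k$. Let $\overline\A\subset S(\g)$ be generated by
$\ft$ and by the coefficients of the polynomials
\begin{align*}
t\longmapsto p(X_{k-1}+t\mu_k),\qquad p\in S(\fl_{k-1})^{\fl_{k-1}},\quad
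1\le k\le r .
\end{align*}
Shuvalov \cite{Shu} showed that $\overline\A$ is the limit, as
$\varepsilon\to0$, of the shift of argument subalgebras of the regular elements
$\mu_1+\varepsilon\mu_2+\cdots+\varepsilon^{r-1}\mu_r$. He also showed that it is
a polynomial algebra in $\dim\B+\rk\g$ homogeneous generators. There is a
commutative subalgebra $\A\subset U(\g)$, containing $Z(\g)$, with
$\gr\A=\overline\A$ \cite{Ryb,HKRW}. For $\mathfrak{sl}(n)$ and the chain of
upper left corners, it is the GT subalgebra.

\para\label{levi}
The following lemma takes the place of the orbit count in \ref{nilfiber}.
\begin{Lemma*}
Let $G$ be a connected reductive group, and let $\mu\in\g$ be semisimple with
centralizer $L$. Let $X\colon Y\to\g$ be a morphism from an irreducible variety,
such that $p(X+t\mu)=p(t\mu)$ for all $t$ and all $p\in S(\g)^G$. Then $X$ and
its projection $X_\fl$ to $\fl=\operatorname{Lie}L$ have nilpotent values, and
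$X$ is isotropic if $X_\fl$ is.
\end{Lemma*}
\begin{proof}
Let $\Bbbk$ be an algebraic closure of $\CC(Y)$, and view $X+t\mu$ as an element
of $\g(\Bbbk(t))$. Its semisimple part is conjugate to $t\mu$ over an algebraic
closure. It is already conjugate over $\Bbbk(t)$, since $L$ is connected and
$L$-torsors over $\Bbbk(t)$ are trivial \cite{Ste}. After this conjugation the
nilpotent part lies in the split Lie algebra $\fl(\Bbbk(t))$. Hence $X+t\mu$ lies
in a Borel subalgebra defined over $\Bbbk(t)$.

Since $\B$ is projective, after replacing $Y$ by a cover we obtain a morphism
$\fb\colon Y\times\PP^1\to\B$ with $X(y)+t\mu\in\fb(y,t)$ for $t\in\CC$. The
class of $X+t\mu$ in the abstract Cartan algebra is $t$ times a constant. In
particular $(\fb(y,0),X(y))$ is a lift of $X$ to $T^*\B$.

The Borel subalgebras $\fb(y,\infty)$ contain $\mu$. Those that contain $\mu$
form finitely many closed $L$-orbits, so all the $\fb(y,\infty)$ lie in one
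orbit $L\fb_0$. Put $\fn_0=[\fb_0,\fb_0]$. Locally on $Y\times\PP^1$ write
$\fb=\Ad(g)\fb_0$, so that
\begin{align}\label{E:borel}
\Ad(g^{-1})(X+t\mu)\in t\mu+\fn_0 .
\end{align}
With $d$ the differential along $Y$, set
\begin{align*}
\theta=\langle X+t\mu,\,dg\,g^{-1}\rangle .
\end{align*}
If $g$ is replaced by $gb$, with $b$ in the Borel subgroup of $\fb_0$, then
\eqref{E:borel} shows that $\theta$ changes by the closed form
$t\langle\mu,db\,b^{-1}\rangle$. So $\sigma(t)=d\theta$ is a well-defined
$2$-form on $Y$ that depends holomorphically on $t\in\CC$. For $t=0$ the form
$\theta$ is the pullback of the Liouville form of $T^*\B$.

Near $t=\infty$ put $s=1/t$. We may choose $g=\exp(sa+O(s^2))\,l$, with
$a=a(y)\in\g$ and $l=l(y)\in L$. Then
\begin{align*}
\theta=s^{-1}\langle\mu,dl\,l^{-1}\rangle+\langle X,dl\,l^{-1}\rangle
+\langle\mu,da\rangle+\langle\mu,[a,dl\,l^{-1}]\rangle+O(s).
\end{align*}
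Since $\mu$ is central in $\fl$, the first term is closed and the fourth is zero.
The third is exact. Thus $\sigma(t)$ is holomorphic at infinity, and therefore
constant. We obtain
\begin{align*}
\sigma(0)=d\langle X_\fl,dl\,l^{-1}\rangle .
\end{align*}
The constant term of \eqref{E:borel} in $s$ says that
$\Ad(l^{-1})(X-[a,\mu])\in\fn_0$. Projecting to $\fl$ gives
$X_\fl\in\Ad(l)(\fn_0\cap\fl)$. So $(\fb(y,\infty)\cap\fl,X_\fl)$ is a lift of
$X_\fl$ to the cotangent bundle of the flag variety of $\fl$, and
$\langle X_\fl,dl\,l^{-1}\rangle$ is the pullback of its Liouville form. The two
lifts therefore give the same $2$-form on $Y$.
\end{proof}

\begin{Theorem}\label{T:all-types}
Let $\g$ be any semisimple Lie algebra, and let $\A\subset U(\g)$ be as in
\ref{limits}. Then $U(\g)$ is free as a left and as a right $\A$-module. For
every character $\chi$ of $\A$, the module $U(\g)/U(\g)\ker\chi$ is nonzero, and
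its length is bounded independently of $\chi$. Up to isomorphism, the number of
simple $\g$-modules containing an eigenvector of eigenvalue $\chi$ is finite and
nonzero.
\end{Theorem}
\begin{proof}
Let $X$ be a morphism from an irreducible variety to the zero set of the
homogeneous generators of $\overline\A$. For each $k$, the morphism $X_{k-1}$
satisfies the hypothesis of Lemma \ref{levi} for the Lie algebra $\fl_{k-1}$ and
the element $\mu_k$. The morphism $X_r$ is zero. By descending induction,
$X=X_0$ has nilpotent values and is isotropic. So Proposition \ref{criterion}
applies to any lifts to $\A$ of the generators of $\overline\A$.
\end{proof}

\begin{Remark}
Theorem \ref{T:all-types} does not assert that $\A$ is a Harish-Chandra
subalgebra. That property is what gives meaning to supports and multiplicities,
and it is our reason for using the non-reductive chain in type $C$. Even there,
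we have not classified the finitely many simple quotients of $V(\chi)$ in
general, computed multiplicities for degenerate characters, or given formulas
for the action of $\fsp(2n)$ on tableaux. In view of \cite{KTWWY,Web}, we expect
that for nondegenerate characters the classification is governed by diagram
algebras attached to the groups $W(v)$.
\end{Remark}

\end{document}
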